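\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Singular stochastic porous medium equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study non-negative solutions of the porous medium equation, with any exponent $m>1$, driven by a multiplicative Gaussian noise of regularity $\alpha-2$. We allow any $\alpha\in(0,1)$ above the threshold for variance blow-up, so that arbitrarily many counterterms may be needed. If the noise coefficient vanishes at zero to an order larger than $m(1-\alpha)$, the renormalised approximations are uniformly H\"older continuous, globally in time and up to the degenerate set. If it vanishes to a sufficiently high order, they converge to a limit that is independent of the approximation.
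\end{abstract}

\maketitle

\section{Introduction}

This article concerns the stochastic porous medium equation
\begin{align}\label{i1}
\partial_t u-\Delta u^m=\sigma(u)\xi
\end{align}
for $u\colon[0,\infty)\times\T^d\to[0,\infty)$, where $m>1$. The Gaussian noise $\xi$ has parabolic regularity just below $\alpha-2$ for some $\alpha\in(0,1)$, and it need not be white in time. Spatial white noise in two or three dimensions is a typical example. The product $\sigma(u)\xi$ then has to be renormalised, while the operator on the left loses its smoothing effect at $u=0$. We prove uniform H\"older bounds for the renormalised approximations of \eqref{i1}, and we prove that they converge if $\sigma$ is flat enough at the origin.

\medskip

Each of the two difficulties has its own literature. When $\xi$ is white in time, \eqref{i1} can be treated by It\^o calculus, see \cite{BGW} for Sobolev regularity and \cite{DGG} for space-time white noise in $d=1$. Uniformly parabolic quasilinear equations that need renormalisation were solved for small data or short times in \cite{OWrough,BDH,FG,GH}, and the full subcritical range $\alpha>0$ is addressed in \cite{OSSW,LOTT,BHK}. Global bounds for semilinear equations with multiplicative noise were obtained in \cite{CFW,SZZ}, and recently in the full subcritical range in \cite{ES,SS}. All these pathwise theories need a lower bound on the diffusivity.

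\medskip

We start from an idea of Otto and Weber \cite{OW}, who treat a uniformly parabolic equation with additive noise. They apply the De Giorgi--Nash theorem to an auxiliary function from which the noise has been removed. They do so on a scale much larger than the one on which regularity is measured. The H\"older norm of the solution, assumed finite only qualitatively, then reappears with a small factor and is absorbed. The resulting bound identifies the scale below which the equation is perturbative.

We use this mechanism twice. In Lemma~\ref{L2} it gives a H\"older bound wherever $u$ is comparable to a constant $\lambda$. The auxiliary function is an approximate solution of the noiseless equation, constructed in Lemma~\ref{L1}. In Lemma~\ref{L4} a blow-up version of the argument shows that such regions have a size at least polynomial in $\lambda$. The obstacle there is that infinitely many lower levels of $u$ are present, on which the counterterms can be large. They might add up to a sink of mass at the free boundary. We rule this out with barriers that are steep enough for the noise to be small at every level.

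\medskip

To state the result, let $\xi_\eps$ be a mollification of $\xi$, let $\sigma_\nu$ be $\sigma$ cut off below the level $\nu$, and let $u^0_\nu$ be a smooth positive approximation of the initial datum. We denote by $u_{\eps,\nu}$ the smooth solution of
\begin{align}\label{i2}
\partial_t u-\Delta u^m=\sigma_\nu(u)\xi_\eps-h_{\eps,\nu}(u),\qquad u(0)=u^0_\nu .
\end{align}
The deterministic counterterm $h_{\eps,\nu}$ is defined in \eqref{ct}, and the precise assumptions are listed in Section~\ref{s:set}. We write $\langle\cdot\rangle$ for the expectation.

\begin{theorem}\label{t:main}
Let $m>1$ and $\alpha,\alpha_0\in(0,1)$. There exist $\gamma_0>0$ and $q_0<\infty$, depending only on $d,m,\alpha,\alpha_0$, with the following properties. Let $\xi$ satisfy \eqref{noise}, let $\sigma$ have compact support and vanish at zero to order $q$ in the sense of \eqref{sigma}, and let $u^0\in C^{\alpha_0}(\T^d)$ be non-negative.
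\begin{itemize}
\item[(i)] If $q>m(1-\alpha)$, then the parabolic H\"older semi-norms on $[0,\infty)\times\T^d$ satisfy
\begin{align*}
\sup_{\eps,\nu\in(0,1]}\big\langle [u_{\eps,\nu}]_{\gamma_0}^p\big\rangle<\infty\qquad\mbox{for all }p<\infty .
\end{align*}
\item[(ii)] If $q\ge q_0$, then $u_{\eps,\nu}$ converges in probability as $(\eps,\nu)\to0$, uniformly on $[0,T]\times\T^d$ for every $T$. The limit is H\"older continuous. It does not depend on the mollifier, the cut-off or the approximation of $u^0$. On bounded subsets of $C^{\alpha_0}$, it is continuous in probability as a function of $u^0\in L^1$.
\end{itemize}
\end{theorem}

For spatial white noise on $\T^2$ any $\alpha\in(\frac23,1)$ is admissible, and the counterterm is $C_\eps\,\sigma_\nu\sigma_\nu'(u)/(mu^{m-1})$ with $C_\eps\sim\frac1{2\pi}\log\frac1\eps$. Part (i) then applies for all $m>1$ and all $q>0$. This includes coefficients that equal $u$ or $\sqrt u$ near zero, for which the counterterm can be singular there. The number $q_0$ involves the De Giorgi--Nash exponent and is not explicit. For $m(1-\alpha)<q<q_0$ we obtain tightness and H\"older continuous limit points, but we do not prove that the limit point is unique.

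\medskip

The closest earlier work is that of Tempelmayr and Weber \cite{TW}. For $\alpha>\frac23$, and for noise coefficients that are sufficiently damped near zero, they derive a priori bounds in $L^1$-based norms from the kinetic formulation and a renormalised energy inequality. Bounds of this type give neither continuity nor uniqueness. To our knowledge, Theorem~\ref{t:main} is the first result of either kind for \eqref{i1} with a noise that needs renormalisation and is not white in time, and the first that reaches $\alpha\le\frac23$ for such noises.

Several of our tools are borrowed. The scale-by-scale expansion is a discrete form of the flow approach of Kupiainen \cite{Kup} and Duch \cite{Duch}, see also \cite{CF}. Estimating it through the Malliavin derivative follows \cite{LOTT}. Lemma~\ref{L3} is a perturbed test function argument in the spirit of \cite{Evans}. The viscosity condition at the free boundary goes back to \cite{CV}, and contact set estimates for the pressure were used by Chang-Lara and Santos \cite{CS}.

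\section{Setting}\label{s:set}

We write $z=(t,x)$, $|z|=\max\{\sqrt{|t|},|x|\}$, $D=d+2$ and $A(c)=c^m$. The closed parabolic ball is $B_r(z)$, and its past half is $Q_r(z)$. The centre is omitted when it is the origin. We use $\|\cdot\|$ for the supremum norm and $[\cdot]_\gamma$ for the H\"older semi-norm with respect to $|z|$. For a kernel $\psi$ we set $\psi_\mu(t,x)=\mu^{-D}\psi(\mu^{-2}t,\mu^{-1}x)$. The \emph{level} of a number $c>0$ is the dyadic number $\lambda$ with $\lambda\le c<2\lambda$.

Our assumptions are the following.
\begin{itemize}
\item The noise $\xi$ is a centred stationary Gaussian distribution. It is $1$-periodic in space and $L$-periodic in time, and its law is invariant under $x\mapsto-x$. There is a space $X=L^{p_0}_tL^{p_1}_x$, taken with the normalised measure on a period cell, such that for every Schwartz function $\psi$, all $\mu\le1$ and all $\eta$ in the unit ball of the Cameron--Martin space,
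\begin{align}\label{noise}
\|\psi_\mu*\eta\|_X\le C(\psi)\mu^{\alpha-2+\theta},\qquad\theta:=\tfrac2{p_0}+\tfrac d{p_1}>2-2\alpha .
\end{align}
We set $\xi_\eps=\varrho_\eps*\xi$ for a Schwartz function $\varrho$ of integral one that is even in $x$.
\item The coefficient $\sigma$ is smooth on $(0,\infty)$, vanishes on $[1,\infty)$, and satisfies
\begin{align}\label{sigma}
|\sigma^{(j)}(c)|\le C_j\,c^{q-j}\qquad\mbox{for all }j\ge0 .
\end{align}
We set $\sigma_\nu(c)=\sigma(c)\chi_0(c/\nu)$, where $\chi_0$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$. Then \eqref{sigma} holds uniformly in $\nu$.
\item The data $u^0_\nu$ are smooth, take values in $(0,1]$, are bounded in $C^{\alpha_0}$, and converge uniformly to $u^0$.
\end{itemize}
The upper bound $1$ on the data and on the support of $\sigma$ is a normalisation, by the scaling \eqref{resc} below. Condition \eqref{noise} holds for spatial white noise in $d=2,3$ with $X=L^\infty_tL^2_x$. It holds for space-time white noise in $d=1$ with $X=L^2$; here $L$ can be taken larger than the time horizon. For $d\ge2$, every $\alpha\in(0,1)$ is realised by a fractional integral of white noise, by the Sobolev embedding into $X=L^{D/(2-\alpha)}$. For $d=1$ and $X=L^2$ the restriction on $\theta$ reads $\alpha>\frac14$, the usual condition against variance blow-up.

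\medskip

We next define the counterterm for a coefficient $\sigma$ and a smooth stationary periodic Gaussian field $\zeta$. Let $\Pi$ be the space-time average and $\se$ a formal variable. For $c>0$, let $Y=\sum_{k\ge1}\se^kY_k$ be the formal periodic solution with $\Pi Y=0$ of
\begin{align}\label{ct}
\begin{split}
&\partial_tY-\Delta A(c+Y)=(1-\Pi)\Xi,\\
&\Xi:=\se\,\sigma(c+Y)\zeta-\sum_{2\le k\le2/\alpha}\se^kh_k(c+Y).
\end{split}
\end{align}
We require that $\langle\Xi\rangle$ vanish at all orders $k\le2/\alpha$. At order $k$ this expresses $h_k(c)$ through $Y_1,\dots,Y_{k-1}$ and $h_2,\dots,h_{k-1}$. So the $h_k$ are well defined and smooth, and $h_k(c)$ is a polynomial without constant term in $\sigma(c),\sigma'(c),\dots$. In \eqref{i2} we take $h_{\eps,\nu}=\sum_kh_k$ for the pair $(\sigma_\nu,\xi_\eps)$.

\medskip

Most of the argument is deterministic. A \emph{forcing} is a family $f=(f_k)_{1\le k\le2/\alpha}$ of smooth functions $f_k(z,c)$ that are periodic in $z$ and compactly supported in $c\in(0,\infty)$. The forcing associated with $(\sigma,\zeta)$ is given by $f_1=\sigma(c)\zeta(z)$ and $f_k=-h_k(c)$ for $k\ge2$. A \emph{solution} is a smooth positive function with
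\begin{align}\label{eq}
\partial_tu-\Delta A(u)=\sum_kf_k(z,u).
\end{align}
Solutions obey the comparison principle, and small and large constants are solutions. By the classical theory \cite[Chapter V]{LSU}, data that are bounded away from zero and have bounded derivatives of all orders give a unique global solution. It has the same properties, uniformly in time, and depends smoothly on parameters. For dyadic $\lambda,r$, the \emph{$(\lambda,r)$-rescaling} at $z_0$,
\begin{align}\label{resc}
\hat u(t,x)=\lambda^{-1}u(t_0+r^2\lambda^{1-m}t,\,x_0+rx),
\end{align}
is a solution for the forcing $f^{\lambda,r}$ obtained by writing $r^2\lambda^{-m}f_k(\cdot,\lambda c)$ in the new variables.

We measure a forcing through a formal expansion. Set $I=[\frac18,16]$ and $J=[\frac1{16},32]$. Fix a smooth symbol $0\le\chi\le1$, even in each variable, equal to one on $B_{k_0}$ and supported in $B_{2k_0}$. Here $k_0$ is so small that $B_{2k_0}$ contains no non-zero frequency of $\xi$. Let $P_\mu$ be the corresponding Fourier multiplier at parabolic scale $\mu$, so that $P_\mu P_{2\mu}=P_{2\mu}$. For $c\in J$ put
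\begin{align*}
M_\mu=\mu^{-2}P_{2\mu},\qquad G_\mu=(\partial_t-A'(c)\Delta+M_\mu)^{-1}.
\end{align*}
The symbol being inverted has no zeros, and the kernel of $G_1$ is a truncated heat kernel plus a Schwartz function. By Taylor expansion we regard
\begin{align*}
F[\varphi]=\Delta\big(A(c+\varphi)-A'(c)\varphi\big)+\sum_k\se^kf_k(\cdot,c+\varphi)
\end{align*}
as a formal power series in $(\se,\varphi)$. A superscript $(k,j)$ denotes the symmetric $j$-linear coefficient of $\se^k$, and $k+j$ is its \emph{order}. Since $F^{0,0}=F^{0,1}=0$, the equation
\begin{align}\label{V}
V_\mu[\phi]=G_\mu\big(M_\mu\phi+F[V_\mu[\phi]]\big)
\end{align}
has a unique formal solution without constant term. Thus $c+V_\mu[\phi]$ solves \eqref{eq} with an additional term $M_\mu(\phi-V_\mu[\phi])$, which ties its low frequencies to those of $c+\phi$. We set $U_\mu=P_\mu V_\mu$. For a $j$-linear operator with kernel $T(z;y_1,\dots,y_j)$ let
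\begin{align}\label{kn}
|T|_\mu(z)=\sup_y|T(z;y)|\prod_{i=1}^j\mu^D\Big(1+\frac{|z-y_i|}\mu\Big)^{n'} .
\end{align}

Let $\alpha_1=\alpha_1(d,m)$ be the De Giorgi--Nash exponent for coefficients with values in $A'(J)$. We fix
\begin{align*}
\gamma=\tfrac13\min\{\alpha,\alpha_0,\alpha_1\},\qquad\kappa=\tfrac\gamma3,\qquad\beta\in[\tfrac\alpha2,\alpha).
\end{align*}
The large integers $n,n'$ are chosen in the proof of Lemma~\ref{L1}. We say that $f$ has \emph{size} $N$ if
\begin{align}\label{size}
\big\||U_\mu^{k,j}|_\mu\big\|\le(N\mu^\beta)^k
\end{align}
for all $k\ge1$ with $k+j\le n+2$, all $c\in J$ and all dyadic $\mu\le1$. When $f$ and $u$ depend on a parameter $s$, we write $w=\partial_su$. We then say that $f$ has \emph{slope} $\delta$ if in addition $\||\partial_sU_\mu^{k,j}|_\mu\|\le\delta(N\mu^\beta)^k$. Rescaling $s$ multiplies $w$ and $\delta$ by the same factor. If $f$ has size $N$ and $r\le1$, then $f^{1,r}$ has size $Nr^\beta$ and the same slope.

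The symbol $\lesssim$ hides constants that depend only on $d,m,L$ and the fixed exponents. In probabilistic statements they may also depend on the constants in the assumptions, but never on $\eps$ or $\nu$.

\medskip

The first three lemmas concern a single level. Let $\Omega_r=B_r\cap\{t_-\le t\le t_+\}$, where $t_-<t_+$ and $0\in[t_-,t_+]$. Let $\|g\|_*=\int\sup_x|g(t,x)|\,dt$.

\begin{lemma}\label{L1}
Let $0<N\le K\le K_0$ and let $f$ have size $N$. Let $u\colon\Omega_1\to I$ be a solution with $[u]_\gamma\le K$. Then there is a smooth $v\colon\Omega_{1/2}\to J$ such that on $\Omega_{1/2}$
\begin{align}\label{app}
\|u-v\|+\|\partial_tv-\Delta A(v)\|_*\le C(K_0)K^{1-\kappa}N^\kappa .
\end{align}
If moreover $f$ has slope $1$, $\|w\|\le1$ and $[w]_\gamma\le K$, then there is a smooth $\tilde v$ for which $\|w-\tilde v\|+\|\partial_t\tilde v-\Delta(A'(v)\tilde v)\|_*$ obeys the same bound.
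\end{lemma}

\begin{lemma}\label{L2}
Let $f$ have size $1$ and let $u\colon\Omega_1\to I$ be a solution. If $t_-\ge-1$, assume that $[u(t_-)]_\gamma\le K_1$. Then $[u]_{\gamma,\Omega_{1/2}}\le C(K_1)$. If $|t_\pm|>1$ and $f$ has slope $\delta$, then also
\begin{align}\label{lin}
\|w\|_{B_{1/2}}+[w]_{\gamma,B_{1/2}}\lesssim\int_{B_1}|w|+\delta .
\end{align}
\end{lemma}

In the next lemma only the test functions are confined to one level, while the solutions are not.

\begin{lemma}\label{L3}
Let $u_i$ be solutions on $Q_1$ for forcings of size $N_i\to0$. Let $\phi_i\colon Q_1\to[\frac12,4]$ be bounded in $C^\infty$, with $u_i\ge\phi_i$ and $u_i(0)=\phi_i(0)$. Then
\[
\liminf_{i\to\infty}\big(\partial_t\phi_i-\Delta A(\phi_i)\big)(0)\ge0 .
\]
\end{lemma}

For a solution on $[0,\infty)\times\T^d$, let $r_u(z)$ be the largest $r\le1$ such that
\[
\tfrac12u(z)\le u(z')\le2u(z)\quad\mbox{if}\quad t'\ge0,\ |x'-x|\le r,\ |t'-t|\le r^2u(z)^{1-m}.
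\]

\begin{lemma}\label{L4}
There exists $\Theta=\Theta(d,m,\alpha,\alpha_0)\ge\max\{\frac{2m}\alpha,\frac1\gamma\}$ with the following property. Let $q'>m(1-\beta)$, and assume that
\begin{align}\label{levels}
f^{\lambda,1}\mbox{ has size }\cN\lambda^{q'-m}\mbox{ for every dyadic }\lambda\le1 .
\end{align}
Then every solution $u\colon[0,\infty)\times\T^d\to(0,1]$ satisfies
\begin{align}\label{hol}
r_u\ge\frac{u^\Theta}H\qquad\mbox{and}\qquad[u]_{1/\Theta}\lesssim H^{1/\Theta},
\end{align}
where $H=C_*\big(1+\cN^{1/\beta}+[u(0)]_\gamma^{1/\gamma}\big)$ and $1\le C_*\lesssim1$.
\end{lemma}

\begin{corollary}\label{C1}
In Lemma~\ref{L4}, assume that $q'\ge m+2\Theta/\kappa$ and that the forcings in \eqref{levels} have slope $\delta$. Then for every $T$
\[
\sup_{t\le T}\int_{\T^d}|w(t)|\le C(H,T)\Big(\int_{\T^d}|w(0)|+\delta\Big).
\]
\end{corollary}

The only probabilistic input is the last lemma. We call $\alpha'\in(\beta,\alpha]$ \emph{admissible} if $\theta>2-2\alpha'$ and $\lfloor2/\alpha'\rfloor=\lfloor2/\alpha\rfloor$. This holds for all $\alpha'\le\alpha$ close to $\alpha$.

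\begin{lemma}\label{L5}
Let $\zeta$ be a smooth Gaussian field that satisfies the assumptions on $\xi$, with a time period at most $L$ and with an admissible $\alpha'$ in \eqref{noise}. Let $\sigma$ be smooth with compact support in $(0,\infty)$. Then the forcing associated with $(\sigma,\zeta)$ has a size $N$ with $\langle N^p\rangle\le C(p)$ for all $p$. The bound depends on $\zeta$ and $\sigma$ only through the constants in \eqref{noise} for kernels $\psi$ with compactly supported Fourier transform, and through the norms $\|\sigma^{(j)}\|_J$.
\end{lemma}

\section{Proof of Theorem~\ref{t:main}}

Let $f$ be the forcing associated with $(\sigma_\nu,\xi_\eps)$. For dyadic $\lambda\le1$ set
\[
\hat\sigma(c)=\lambda^{-q}\sigma_\nu(\lambda c),\qquad\hat\zeta(t,x)=\xi_\eps(\lambda^{1-m}t,x).
\]
The derivatives of $\hat\sigma$ are bounded on $J$, uniformly in $\lambda$ and $\nu$. The time change shortens the period and preserves the norm of $X$. It also increases all time frequencies, so a frequency cut-off at scale $\mu$ in the new variables factors through one at a comparable scale in the old variables. Hence Lemma~\ref{L5} applies to $(\hat\sigma,\hat\zeta)$ uniformly. The associated forcing $\hat f$ thus has a size $N_\lambda$ whose moments are bounded uniformly in $\lambda,\eps,\nu$.

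Rescaling \eqref{ct} gives $f_k^{\lambda,1}=\lambda^{k(q-m)}\hat f_k$. This amounts to multiplying $\se$ by $\lambda^{q-m}$, so $f^{\lambda,1}$ has size $\lambda^{q-m}N_\lambda$. For any $q'<q$, condition \eqref{levels} therefore holds with
\begin{align}\label{calN}
\cN=\sum_\lambda\lambda^{q-q'}N_\lambda ,
\end{align}
and all moments of $\cN$ are bounded uniformly. If $q>m(1-\alpha)$, we choose $\beta$ and $q'$ with $m(1-\beta)<q'<q$. The maximum principle gives $u_{\eps,\nu}\le1$, and Lemma~\ref{L4} yields (i) with $\gamma_0=1/\Theta$.

\medskip

For (ii) we take $q_0=m+1+2\Theta/\kappa$, $q'=q-1$ and $\beta=\alpha/2$. Let $\eps'\le\eps$, let $\varrho'$ be a second mollifier, and consider
\[
\zeta_s=\big(\varrho_\eps+s(\varrho'_{\eps'}-\varrho_\eps)\big)*\xi .
\]
Fix $\varsigma>0$ such that $\alpha-\varsigma$ is admissible. We have $\|\psi_\mu*(\varrho'_{\eps'}-\varrho_\eps)\|_{L^1}\lesssim(\eps/\mu)^\varsigma$. So for all $|s|\le\eps^{-\varsigma}$, the preceding argument applies uniformly to $\zeta_s$, with exponent $\alpha-\varsigma$.

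The counterterm $h_k$ of $(\sigma_\nu,\zeta_s)$ is a polynomial of degree at most $k$ in $s$, and hence so is $U^{k,j}_\mu$. We apply Lemma~\ref{L5} at $n+3$ equally spaced points of $[-\eps^{-\varsigma},\eps^{-\varsigma}]$ and use Lagrange interpolation. This shows that \eqref{levels} holds for all $s\in[0,1]$ simultaneously, with slope $\eps^\varsigma$ and with an $\cN$ whose moments are bounded uniformly.

Let $u'_{\eps',\nu}$ solve \eqref{i2} with mollifier $\varrho'$ and with a second datum $\bar u^0_\nu$. We interpolate the data linearly in $s$ and integrate Corollary~\ref{C1} over $s\in[0,1]$. This gives
\begin{align}\label{cauchy}
\sup_{t\le T}\|u_{\eps,\nu}-u'_{\eps',\nu}\|_{L^1}\le\mathcal C\big(\|u^0_\nu-\bar u^0_\nu\|_{L^1}+\eps^\varsigma\big),
\end{align}
where the random constants $\mathcal C$ are tight, uniformly in $\eps,\eps',\nu$.

\medskip

It remains to remove the cut-off for fixed $\eps$. On periodic functions of average zero, the inverse of $\partial_t-A'(c)\Delta$ is bounded in $C^0_tC^j_x$, uniformly in $c\in J$ and in time periods at most $L$. For fixed $\eps$, the counterterms of $(\hat\sigma,\hat\zeta)$ are therefore bounded in $C^1(J)$, uniformly in $\lambda$ and $\nu$. Since $q\ge m$, it follows that $\sigma_\nu$ and $h_{\eps,\nu}$ are Lipschitz, uniformly in $\nu$. They vanish at zero, and on $(2\nu,\infty)$ they do not depend on the cut-off. Kato's inequality and Gronwall's lemma now give
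\[
\sup_{t\le T}\|u_{\eps,\nu}-u_{\eps,\nu'}\|_{L^1}\le C(\eps,T,\|\xi_\eps\|)\big(\nu+\nu'+\|u^0_\nu-u^0_{\nu'}\|_{L^1}\big),
\]
also when two different cut-off functions are used.

Together with \eqref{cauchy}, this shows that $u_{\eps,\nu}$ is Cauchy in probability in $C([0,T];L^1)$. It also shows that the limit is independent of all choices and continuous in $u^0$. Interpolation with (i) upgrades the convergence to uniform convergence.

\section{Proof of Lemma~\ref{L1}}

Constants in this section may depend on $K_0$. We extend $u$ to a smooth function $\R^{1+d}\to J$ with bounded derivatives and $[u]_\gamma\le2K$. For this, take any smooth extension and compose it with a smooth map onto a small neighbourhood of $\Omega_1$ that fixes $\Omega_1$ and is $1$-Lipschitz in $t$ and in $x$.

Let $\mu\le1$ be dyadic and $\omega=K\mu^\gamma$. Given a base point $z$, we write $g=O(\eta)$ if $g$ and its derivatives, measured in units of $\mu$, are bounded at every $y$ by $C\eta(1+|y-z|/\mu)^{C'}$. If the frequencies of $g$ are of order at most $1/\mu$, it suffices to bound $g$ itself. The exponents $C'$ below are bounded in terms of $n$, and we take $n'$ larger than all of them plus $D$.

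By \eqref{V}, $V_\mu[\phi]$ depends on $\phi$ only through $P_\mu\phi$. For $c=u(z)$ we have $P_\mu(u-c)=O(\omega)$. Each $V^{0,j}_\mu$ is a rescaled operator with Schwartz kernel, and $N\mu^\beta\le\omega$. Hence
\begin{align}\label{ord}
U^{k,j}_\mu[u-c]=O(\omega^{k+j}).
\end{align}
We define the remainder and a weight by
\begin{align*}
R_\mu^c&=P_\mu(u-c)-\sum_{1\le k+j\le n}U_\mu^{k,j}[u-c],\\
\pi_\mu(z)&=\omega\Big(1+\frac{d(z)}\mu\Big)^{-(n-1)\gamma},
\end{align*}
where $d(z)\le1$ is the distance to the complement of $\Omega_1$. Note that $\omega^n\lesssim\pi_\mu$. The main task is to prove
\begin{align}\label{S}
S:=\sup_{\mu,z}\frac{|R_\mu^{u(z)}(z)|}{\pi_\mu(z)}\lesssim1 .
\end{align}

\medskip

We first record how the expansion depends on $c$. The equation for $c+V_\mu[\phi]$ involves $c$ and $\phi$ only through $c+\phi$. Its derivative in $c$ and its derivative in the direction $\phi=1$ thus solve the same linear equation, and they agree by induction on the order. That is, $V^{0,1}_\mu[1]=1$ and
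\begin{align}\label{rec}
\partial_cV_\mu^{k,j}=(j+1)V_\mu^{k,j+1}[1,\cdot\,]\qquad\mbox{for }k+j\ge1 .
\end{align}
In $\partial_cR^c_\mu$ all terms therefore cancel, except for those of the form $U^{k,j+1}_\mu[1,u-c,\dots,u-c]$ with $k+j=n$. Integrating in $c$ gives
\begin{align}\label{rec2}
|R_\mu^{u(z)}(y)-R_\mu^{u(y)}(y)|\lesssim\omega^{n+1}\Big(1+\frac{|y-z|}\mu\Big)^{n+1}.
\end{align}

\medskip

Next we check that $S$ is finite. In this paragraph only, constants may depend on $u$ and $f$. Let $c=u(z)$, so that $\phi=u-c=O(\mu)$. The extension solves \eqref{eq} up to a smooth error that vanishes on $\Omega_1$, and $G_\mu$ maps this error to $O(\pi_\mu(z))$. By Taylor's formula,
\[
\phi=G_\mu\Big(M_\mu\phi+\sum_{k}\sum_{j\le n}F^{k,j}[\phi]\Big)+O(\pi_\mu(z)).
\]
Since $k\le2/\alpha$, we have $\mu^2\le\mu^{k\gamma}$, so $G_\mu F^{k,j}$ carries a factor $\mu^{k\gamma}$. Substituting the identity into itself $n$ times reproduces the terms of $V_\mu[\phi]$ of order at most $n$. All other terms are $O(\mu^{(n+1)\gamma}+\pi_\mu(z))$. Hence $S<\infty$.

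\medskip

We now relate the scales $\mu$ and $2\mu$. With $\mathsf Q=1-\frac14P_{4\mu}$ we have $M_\mu-M_{2\mu}=M_\mu\mathsf Q$. Uniqueness in \eqref{V} then gives
\[
V_{2\mu}[\phi]=V_\mu\big[\phi-\mathsf Q(\phi-V_{2\mu}[\phi])\big].
\]
Let $U'$ be the part of $U_\mu$ of order at least two. Put
\[
\mathsf B=(1-G_\mu M_\mu\mathsf Q)^{-1}=1+G_{2\mu}M_\mu\mathsf Q .
\]
Since $U^{0,1}_\mu=G_\mu M_\mu$, the formal series $\mathsf Z=P_\mu(\phi-V_{2\mu}[\phi])$ satisfies
\[
\mathsf Z=\mathsf B\big(P_\mu\phi-U_\mu[\phi]\big)+\mathsf B\big(U'[\phi]-U'[\phi-\mathsf Q\mathsf Z]\big).
\]
Take $c=u(z)$ and $\phi=u-c$. By induction and \eqref{size}, the part of $\mathsf Z$ of order $i\le n$ is $O(\omega^i)$. Let $Z$ be the sum of these parts at $\se=1$, and truncate $U'$ in the same way. Then $R^c_{2\mu}=P_{2\mu}Z$ and
\begin{align}\label{Z}
Z=\mathsf BR^c_\mu+\mathsf B\big(U'[\phi]-U'[\phi-\mathsf QZ]\big)+O(\omega^{n+1}).
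\end{align}

We know that $Z=O(\omega)$. If also $Z=O(\eta)$, then the middle term of \eqref{Z} is $O(\omega\eta)$. By \eqref{rec2}, $R^c_\mu=O((S+1)\pi_\mu(z))$. Using \eqref{Z} $n$ times, starting from $\eta=\omega$, we obtain $Z=O((S+1)\pi_\mu(z))$. Let $\mathsf b$ be the kernel of $P_{2\mu}\mathsf B$. One more use of \eqref{Z} and \eqref{rec2} gives
\[
|R^c_{2\mu}(z)|\le S\int|\mathsf b(z-y)|\pi_\mu(y)\,dy+C(S+1)\omega\pi_\mu(z).
\]

The kernel $\mathsf b$ is a rescaled Schwartz function. Its $L^1$ norm is at most a constant $C_0$ that is independent of $n$. We fix $n$ with
\[
(n-1)\gamma\ge3\qquad\mbox{and}\qquad(C_0+2)(\tfrac23)^{(n-1)\gamma}\le\tfrac12 .
\]
Suppose that $d(z)\ge\Lambda\mu$ with $\Lambda$ large. Then the integral is at most $(C_0+1)\pi_\mu(z)$, by dominated convergence. Moreover $C\omega\le1$, because $\mu\le1/\Lambda$. Finally $\pi_\mu(z)\le(\frac23)^{(n-1)\gamma}\pi_{2\mu}(z)$. Together these give $|R^c_{2\mu}(z)|\le\frac12(S+1)\pi_{2\mu}(z)$. If instead $d(z)<\Lambda\mu$, then \eqref{ord} gives $|R^c_{2\mu}(z)|\lesssim\omega\lesssim\pi_{2\mu}(z)$. Hence $S\le\frac12S+C$, and \eqref{S} follows.

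\medskip

To construct $v$ we discard the terms that contain the forcing, and set $v^c=c+\sum_{j=1}^nV^{0,j}_\mu[u-c]$. Assume that $\mu$ is small, and let $c=u(z)$. Then $v^c-c=O(\omega)$. By \eqref{V} with $\se=0$ and Taylor's formula,
\[
|\partial_tv^c-\Delta A(v^c)-M_\mu(u-v^c)|(z)\lesssim\mu^{-2}\omega^{n+1}.
\]
Furthermore, by \eqref{S}, \eqref{rec2} and \eqref{size},
\[
P_\mu(u-v^c)=R^c_\mu+\sum_{k\ge1,\ k+j\le n}U^{k,j}_\mu[u-c]=O(\pi_\mu(z)+N).
\]
We glue these functions by $v(z)=\int\psi_\mu(z-y)v^{u(y)}(z)\,dy$, where $\psi$ is a bump function of integral one. The cancellation behind \eqref{rec2} shows that $v-v^{u(z)}$ and its derivatives in units of $\mu$ are $\lesssim\omega^{n+1}$ at $z$. Therefore
\[
|u-v|\lesssim\omega,\qquad|\partial_tv-\Delta A(v)|\lesssim\mu^{-2}(\pi_\mu+N).
\]
On $\Omega_{1/2}$ we have $d(z)\ge\min\{\frac12,\sqrt{t-t_-},\sqrt{t_+-t}\}$, so $\|\mu^{-2}\pi_\mu\|_*\lesssim\omega$. The choice $\mu\approx(N/K)^{1/3}$ gives \eqref{app} when $N/K$ is small. Otherwise the constant $v=u(0)$ will do.

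\medskip

For the statement on $w$ we repeat the proof over the algebra $\R[\iota]/(\iota^2)$, with norm $|a+\iota b|=|a|+|b|$. A quantity $g$ that depends smoothly on $(s,c)$ is extended to $c+\iota c'$ by $g+\iota(c'\partial_cg+\partial_sg)$. Multilinear operators are extended multilinearly over the algebra. By the chain rule, this respects sums, products and compositions. Thus all the identities above persist, and $u+\iota w$ solves the extension of \eqref{eq}.

For $|c'|\le2$ and $k+j\le n+1$, the extended $U^{k,j}_\mu$ satisfy \eqref{size} up to a constant, by \eqref{rec} and the assumption on the slope. The norm of the extended $\mathsf b$ is still independent of $n$, and we take $C_0$ large enough to cover it. The proof used nothing else. It produces a function $v+\iota\tilde v$, and the $\iota$-component of \eqref{app} is the claim.

\section{Proof of Lemma~\ref{L2}}

We use the De Giorgi--Nash theorem \cite[Theorem 6.28]{Lieberman} in the following form. If $v\colon\Omega_{1/2}\to J$ solves $\partial_tv-\nabla\cdot A'(v)\nabla v=g$, then for $r\le\frac12$
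\begin{align}\label{dgn}
\osc_{\Omega_r}v\lesssim r^{\alpha_1}\osc_{\Omega_{1/2}}v+\osc_{\Omega_{1/2}\cap\{t=t_-\}}v+\|g\|_* .
\end{align}
To deduce this from the interior estimate for homogeneous equations, subtract a solution of the linear Cauchy problem with source $g$ and with datum $v(t_-)$ minus a constant. By the maximum principle it is bounded by the last two terms. The difference is constant at time $t_-$, so it extends to earlier times as a solution.

Let $d(z)=1-|z|$ and
\[
E=\sup_{z\ne z'\in\Omega_1}d(z)^\gamma\frac{|u(z)-u(z')|}{|z-z'|^\gamma}.
\]
This is finite because $u$ is smooth. Choose $z,z'$ for which the quotient is at least $E/2$. Put $\ell=|z-z'|$ and $a=E(\ell/d(z))^\gamma$, so that $a\le2|u(z)-u(z')|\le32$. Let $\Lambda$ be large, and let $r$ be dyadic with $\Lambda\ell\le r<2\Lambda\ell$. If $E$ is large in terms of $\Lambda$, then $r\le d(z)/2$.

After the $(1,r)$-rescaling at $z$, the solution has semi-norm at most $K=4\Lambda^\gamma a$. The forcing has size $N=r^\beta\le2\Lambda a/E$. The oscillation at time $t_-$ is $\lesssim K_1\Lambda a/E$. We apply \eqref{dgn}, with radius $1/\Lambda$, to the function $v$ of Lemma~\ref{L1} and obtain
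\[
\tfrac a2\le|u(z)-u(z')|\le C\Lambda^{\gamma-\alpha_1}a+C(\Lambda,K_1)E^{-\kappa}a .
\]
Since $\gamma<\alpha_1$, we can fix $\Lambda$ so that the first term is absorbed. Hence $E\le C(K_1)$, which is the first claim.

\medskip

We turn to \eqref{lin}. Put
\[
W(z)=\|w\|_{B_{d(z)/2}(z)}+d(z)^\gamma[w]_{\gamma,B_{d(z)/2}(z)}+\delta .
\]
We claim that for each $\eta>0$ there is $\ell_0>0$, independent of $u$, $w$, $f$ and $z$, such that
\begin{align}\label{imp}
\osc_{B_{\ell d(z)}(z)}w\le\eta\,\ell^\gamma W(z)\qquad\mbox{for }\ell\le\ell_0 .
\end{align}
We may normalise $W(z)=1$. Consider any sequence of configurations with $\ell\to0$, and rescale at $z$ by a dyadic $r\approx\Lambda\ell d(z)$. By the first part, Lemma~\ref{L1} applies with $K=C(\Lambda\ell)^\gamma\to0$ and $N=r^\beta$, and $N/K\to0$.

Along a subsequence, the rescaled functions $(u-u(z))/K$ and $(w-w(z))/K$ converge uniformly to functions $y,\tilde y$ bounded by one. By Lemma~\ref{L1}, in the sense of distributions on $B_{1/2}$,
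\[
\partial_ty=a_0\Delta y,\qquad\partial_t\tilde y=a_0\Delta\tilde y+a_1\Delta y .
\]
Here $a_0=\lim A'(u(z))$ and $a_1=\lim A''(u(z))w(z)$ are bounded constants. Interior estimates for the heat equation give $\osc_{B_{1/\Lambda}}\tilde y\lesssim1/\Lambda$. So the upper limit of $\ell^{-\gamma}\osc_{B_{\ell d(z)}(z)} w$ is $\lesssim\Lambda^{\gamma-1}$. As $\Lambda$ is arbitrary, \eqref{imp} follows.

Comparing $w(z)$ with its average over $B_{\ell_0d(z)}(z)$, we get
\[
|w(z)|\le\eta\,\ell_0^\gamma W(z)+C(\ell_0d(z))^{-D}\int_{B_1}|w| .
\]
We bound H\"older quotients over distances below $\ell_0d(z)$ by \eqref{imp}, and the others by the last inequality. For the finite quantity $E'=\sup_zd(z)^DW(z)$ this yields $E'\le C\eta E'+C(\eta)\int_{B_1}|w|+\delta$. A small $\eta$ gives \eqref{lin}.

\section{Proof of Lemma~\ref{L3}}

Suppose that, along a subsequence, $\phi_i\to\phi$ in $C^\infty$ with $(\partial_t\phi-\Delta A(\phi))(0)<0$. Fix $\eta>0$ so small that $\phi-\eta|x|^2$ has the same property. For small $\tau>0$, let $\psi$ solve $\partial_t\psi=\Delta A(\psi)$ on $[-\tau,0]\times\R^d$ with
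\[
\psi(-\tau,x)=\phi(-\tau,x)-\eta|x|^2-2\tau^2\qquad\mbox{for }|x|\le1 .
\]
The datum is extended to $\R^d$ with values in $[\frac14,8]$ and with derivatives bounded uniformly in $\tau$. Expanding in time, we find $\psi(0)\ge\phi(0)+c\tau-C\tau^2$ for some $c>0$, and $\psi\le\phi-\eta+C\tau$ on $\{|x|=1\}$. We can therefore fix $\tau\le\frac14$ such that
\begin{align}\label{psi}
\psi(0)\ge\phi(0)+2\tau^2,\qquad\psi\le\phi-2\tau^2\ \mbox{ on }\Gamma,
\end{align}
where $\Gamma$ is the parabolic boundary of $[-\tau,0]\times\{|x|\le1\}$.

Let $\psi_i$ solve \eqref{eq} with the forcing of $u_i$ and the same datum as $\psi$. We claim that $\|\psi_i-\psi\|<\tau^2$ for large $i$. If not, let $t_i$ be the first time at which the spatial supremum of $|\psi_i-\psi|$ equals $\tau^2$. Choose $x_i$ with $|\psi_i-\psi|(t_i,x_i)\ge\tau^2/2$. Up to time $t_i$ the function $\psi_i$ takes values in $I$, so it is uniformly H\"older by Lemma~\ref{L2}. In particular $t_i$ stays away from $-\tau$.

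By Lemma~\ref{L1}, the translates of $\psi_i$ by $x_i$ converge along a subsequence to a bounded solution of the noiseless equation. The translates of $\psi$ converge to a solution with the same datum. The two limits differ, which contradicts uniqueness for this uniformly parabolic Cauchy problem. This proves the claim.

By \eqref{psi} we now have $\psi_i\le\phi_i\le u_i$ on $\Gamma$ for large $i$. The comparison principle gives $u_i(0)\ge\psi_i(0)>\phi_i(0)$, a contradiction.

\section{Proof of Lemma~\ref{L4}}

We first show that the first inequality in \eqref{hol} implies the second. Let $\lambda$ be the level of $u(z)$, and let $r$ be the largest dyadic number with
\begin{align}\label{rz}
r\le2^{-m}\lambda^\Theta/H .
\end{align}
The $(\lambda,r)$-rescaling at $z$ takes values in $[\frac12,4]$ on the part of $B_1$ where it is defined. Since $\Theta\beta\ge m$ and $\Theta\gamma\ge1$, its forcing has size $\cN\lambda^{q'-m}r^\beta\le1$, and its initial datum has semi-norm at most one. If $u(z')\le u(z)$, Lemma~\ref{L2} and $\lambda\le1$ give
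\begin{align}\label{hol2}
|u(z)-u(z')|\lesssim\lambda\min\Big\{1,\frac{|z-z'|}r\Big\}^\gamma\lesssim(H|z-z'|)^{1/\Theta}.
\end{align}

\medskip

The quantity $\sup u^\Theta/r_u$ is finite, because $u$ is Lipschitz and bounded away from zero. Suppose that the first inequality in \eqref{hol} fails for every $C_*$. Then there are forcings and solutions $u_i$ such that $E_i=\sup u_i^\Theta/r_{u_i}$ satisfies
\[
E_i\to\infty,\qquad\cN_iE_i^{-\beta}\to0,\qquad[u_i(0)]_\gamma E_i^{-\gamma}\to0 .
\]
Pick $z_i$ at which the quotient is at least $E_i/2$. Let $\lambda_i$ and $r_i$ be the levels of $u_i(z_i)$ and $r_{u_i}(z_i)$, so that $r_i\lesssim\lambda_i^\Theta/E_i$. Let $\hat u_i$ be the $(\lambda_i,r_i)$-rescaling at $z_i$, which is defined for $t\ge-T_i$. It has the following properties.
\begin{itemize}
\item[a)] We have $\hat u_i(0)\in[1,2)$, and $\hat u_i$ leaves $[\frac12\hat u_i(0),2\hat u_i(0)]$ somewhere in $B_2$.
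\item[b)] The rescaled radius $r_{u_i}/r_i$ is everywhere at least $2^{-\Theta-1}\hat u_i^\Theta$. If $\hat u_i(z)>4$, the cylinder that defines this radius at $z$ cannot contain the origin. Hence
\begin{align}\label{gr}
\hat u_i(t,x)\lesssim(1+|t|+|x|)^{1/\Theta}.
\end{align}
\item[c)] The semi-norm $[\hat u_i(-T_i)]_\gamma$ tends to zero.
\item[d)] If $\lambda$ is the level of a value of $\hat u_i$ and $rr_i\le1$, then the $(\lambda,r)$-rescalings of $\hat u_i$ have forcings of size $N_i\lambda^{q'-m}r^\beta$. Here $N_i=\cN_i\lambda_i^{q'-m}r_i^\beta\to0$.
\end{itemize}
By the argument for \eqref{hol2}, the $\hat u_i$ are locally equicontinuous. Along a subsequence, $T_i\to T\in[0,\infty]$ and $\hat u_i$ converges locally uniformly to a continuous $\bar u\ge0$ that satisfies \eqref{gr}. By a), $\bar u$ is not constant. By c), $\bar u(-T)$ is constant if $T<\infty$.

By Lemma~\ref{L1}, $\bar u$ solves the noiseless equation on $\{\bar u>0\}$, and so it is smooth there. The pressure $p=\frac m{m-1}\bar u^{m-1}$ thus satisfies
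\begin{align}\label{pr}
\mathcal Lp:=\partial_tp-(m-1)p\Delta p-|\nabla p|^2=0\qquad\mbox{on }\{p>0\}.
\end{align}
We will reach a contradiction by showing that $p$ is constant. Equation \eqref{pr} alone does not imply this, as $\bar u^m=(1-|x|^{2-d})_+$ shows for $d\ge3$.

\medskip

The missing information is a condition at the free boundary. Let $\phi$ be smooth, with $p\ge\phi$ on some $Q_R(z_0)$, $p(z_0)=\phi(z_0)=0$ and $\nabla\phi(z_0)\ne0$. We claim that
\begin{align}\label{fb}
\partial_t\phi(z_0)\ge|\nabla\phi(z_0)|^2 .
\end{align}
Suppose not, and take $z_0=0$. Set $\bar\phi=\phi+\varsigma(\frac{R^2}4-|x|^2+t)$. If $\varsigma$ and then $R$ are small, there is $c>0$ such that $|\nabla\bar\phi|\ge c$ and $\mathcal L\bar\phi\le-c$ on $Q_R$, and $\bar\phi\le\phi-c$ on $Q_R\setminus Q_{3R/4}$. Also $\bar\phi(0)>0$.

Since $q'>m(1-\beta)$, we can fix $\vartheta\in(0,1)$ with
\begin{align}\label{thr}
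q'-m+\beta(m-\vartheta)\ge0 .
\end{align}
For $\eta\ge0$, let $b=b_\eta$ vanish on $(-\infty,0]$, be positive on $(0,\infty)$, and solve
\[
(b^m)'=b+\eta b^\vartheta .
\]
Then $b_0(y)$ is the density with pressure $y_+$, and $b_\eta\to b_0$ locally uniformly as $\eta\to0$. On $\{\bar\phi>0\}$ the function $\Phi=b(\bar\phi)$ satisfies
\[
\partial_t\Phi-\Delta\Phi^m=b'\big(\partial_t\bar\phi-mb^{m-1}\Delta\bar\phi-|\nabla\bar\phi|^2-\eta\vartheta b^{\vartheta-1}|\nabla\bar\phi|^2\big).
\]
As $\eta\to0$, the sum of the first three terms in the bracket tends uniformly to $\mathcal L\bar\phi$. We fix $\eta>0$ so small that this sum is negative, and that $\bar u>\Phi$ on the closure of $\{\bar\phi>0\}\cap Q_R\setminus Q_{3R/4}$. Until the end of this step, constants may depend on $\eta$ and $\bar\phi$. The equation for $b$ gives $b'\approx b^{1-(m-\vartheta)}$ and $|b^{(j)}|\lesssim b^{1-j(m-\vartheta)}$. In particular,
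\begin{align}\label{strict}
\partial_t\Phi-\Delta\Phi^m\le-c\,\Phi^{2\vartheta-m}\qquad\mbox{on }Q_R\cap\{\bar\phi>0\}.
\end{align}

Recall that $\hat u_i$ is positive. For large $i$ we thus have $\hat u_i>\Phi$ on $Q_R\setminus Q_{3R/4}$, while $\hat u_i(0)<\Phi(0)$. So there is a first point of contact in $Q_{3R/4}$, and $\Phi>0$ there. Let $\lambda$ be the level of $\Phi$ at this point; it may be arbitrarily small. Choose a dyadic $r\approx c'\lambda^{m-\vartheta}$, with $c'>0$ small and independent of $i$, and note that $r^2\lambda^{1-m}\lesssim r$.

By the bounds on $b^{(j)}$, the $(\lambda,r)$-rescalings of $\Phi$ at the contact points are defined on $Q_1$, take values in $[\frac12,4]$, and are bounded in $C^\infty$. By \eqref{strict}, the operator $\partial_t-\Delta A$ applied to them is at most $-c\,r^2\lambda^{2\vartheta-2m}$ at the origin, which is bounded away from zero. By d) and \eqref{thr}, the rescaled forcings have size $\lesssim N_i\to0$. This contradicts Lemma~\ref{L3}, and \eqref{fb} is proved.

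\medskip

A first consequence is a maximum principle: if $p(t_*)\le c_0$ or $p(t_*)\ge c_0>0$ on $\R^d$, then the same bound holds at all later times. To see this, fix a bounded time interval and consider
\[
\phi^\pm=c_0\pm\big(\eta+\eta|x|^2+\eta^{1/4}(t-t_*)\big)\qquad\mbox{on }\{|x|\le\eta^{-3/4}\}.
\]
For small $\eta$ we have $\pm\mathcal L\phi^\pm\ge\eta^{1/4}-C\eta^{1/2}>0$. On the lateral boundary, $\phi^-<0\le p<\phi^+$, by \eqref{gr} and $\Theta\ge2m$. Now \eqref{pr} excludes a first contact of $p$ with $\phi^\pm$ at a positive value, and \eqref{fb} excludes one with $\phi^-$ at the value zero. We conclude by letting $\eta\to0$. If $T<\infty$, this already shows that $p$ is constant. From now on let $T=\infty$.

\medskip

The second consequence is a decay estimate. There is $c_1=c_1(d,m)\in(0,\frac1{32})$ such that, for every continuous $p\ge0$ satisfying \eqref{pr} and \eqref{fb},
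\begin{align}\label{dec}
p\le1\mbox{ on }Q_1\ \mbox{ and }\ p(0)\le c_1\quad\Longrightarrow\quad p\le1-c_1\mbox{ on }Q_{c_1}.
\end{align}
For $(s,y)$ in the set $\Sigma=(-1,-\frac12)\times\{|y|<\frac18\}$, consider
\[
\phi(t,x)=\frac\tau4-\frac{|x-y|^2}\tau,\qquad\tau=t-s>0 .
\]
This function satisfies $\partial_t\phi=\phi/\tau+\frac12|\nabla\phi|^2$ and $\phi(0)\ge\frac3{32}>p(0)$. For $t\le0$ we have $\phi\le\frac14$, and the cone $\{\phi\ge0\}$ lies in $\{|x|\le\frac58\}$.

If $p(s,y)>0$, then $p>\phi$ near the tip of the cone. So there is a first point of contact $(t,x)$ in the cone, with $t<0$. On the boundary of the cone $|\nabla\phi|=1$ and $\partial_t\phi=\frac12$, so \eqref{fb} forces $p(t,x)>0$. At the contact point, $\nabla p=\nabla\phi$, $\nabla^2(p-\phi)\ge0$ and $\partial_t(\phi-p)\ge0$. By \eqref{pr},
\[
\partial_t(\phi-p)+(m-1)\phi\,\Delta(p-\phi)=\mathcal L\phi\lesssim\frac\phi\tau .
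\]
Hence
\begin{align}\label{cont}
|\partial_t(p-\phi)|\lesssim\frac\phi\tau,\qquad|\nabla^2(p-\phi)|\lesssim\frac1\tau .
\end{align}

The contact point determines the parameters through $\tau=4p/(1-|\nabla p|^2)$ and $y=x+\frac\tau2\nabla p$. This defines a smooth map $(t,x)\mapsto(s,y)$ on the open set $\{p>0,\ |\nabla p|<1\}$. We compute its Jacobian by differentiating the relation $(p-\phi,\nabla(p-\phi))=0$. The determinant with respect to $(t,x)$ is $\partial_t(p-\phi)\det\nabla^2(p-\phi)$. The determinant with respect to $(s,y)$ has modulus
\[
\Big(\frac2\tau\Big)^d\Big(\partial_t\phi-\frac{2|x-y|^2}{\tau^2}\Big)=\Big(\frac2\tau\Big)^d\,\frac\phi\tau .
\]
By \eqref{cont}, the Jacobian is bounded on the contact set.

Let $\Sigma'=Q_1\cap\{|x|\le\frac58,\ p\le\frac14\}$. The area formula gives $|\Sigma\cap\{p>0\}|\lesssim|\Sigma'|$. The rest of $\Sigma$ lies in $\Sigma'$, so $|\Sigma'|\gtrsim1$. The function $b_0(1)-\max\{\bar u,b_0(\frac12)\}$ is a non-negative supersolution on $Q_1$ of a uniformly parabolic linear equation in divergence form. On $\Sigma'$ it equals a positive constant. We discard from $\Sigma'$ thin time layers near $t=-1$ and $t=0$. The weak Harnack inequality \cite[Theorem 6.18]{Lieberman} then bounds this function from below on a small cylinder $Q_{c_1}$. This proves \eqref{dec}.

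\medskip

We finally fix $\Theta$ so large that
\begin{align}\label{Theta}
(c_1/2)^{2(m-1)/\Theta}>1-c_1 .
\end{align}
Fix a point $z_0$ and write $Q(M,R)=\{|x-x_0|\le R,\ 0\le t_0-t\le R^2/M\}$. Conditions \eqref{pr} and \eqref{fb} are invariant under $p\mapsto M^{-1}p(t_0+R^2t/M,x_0+Rx)$. So \eqref{dec} says the following: if $p\le M$ on $Q(M,R)$ and $p(z_0)\le c_1M$, then the first bound also holds for the pair $((1-c_1)M,c_1R/2)$.

By \eqref{gr}, we may start from any large $R$ with $M=CR^{2(m-1)/\Theta}$. We iterate until $M$ falls below a given number $M_*>p(z_0)/c_1$. By \eqref{Theta}, the radius that remains tends to infinity with $R$. Thus $p\le p(z_0)/c_1$ on $\{t\le t_0\}$, and by the maximum principle everywhere.

Since $z_0$ is arbitrary, $p$ lies between two positive constants. The entire solution $\bar u$ is then constant by the De Giorgi--Nash estimate. This is the desired contradiction.

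\section{Proof of Corollary~\ref{C1}}

Consider first a solution $u\colon B_1\to I$ for a forcing of size $N\le1$ and slope $\delta$. Put $W=\int_{B_1}|w|+\delta$. Lemmas~\ref{L2} and \ref{L1} provide $v,\tilde v$ on $B_{1/4}$ with $\|u-v\|\lesssim N^\kappa$ and
\[
\|w-\tilde v\|+\|g\|_*\lesssim N^\kappa W,\qquad g:=\partial_t\tilde v-\Delta(A'(v)\tilde v).
\]
Kato's inequality gives $\partial_t|\tilde v|\le\Delta(A'(v)|\tilde v|)+|g|$. We test this with a function $\psi\ge0$ that is supported in $B_{1/4}$ and has $\|\psi\|_{C^2}\lesssim1$. Replacing $(v,\tilde v)$ by $(u,w)$ afterwards, we obtain for $t'<t''$
\begin{align}\label{kato}
\Big[\int|w|\psi\,dx\Big]_{t'}^{t''}\le\int_{t'}^{t''}\!\!\int|w|\big(\partial_t\psi+A'(u)\Delta\psi\big)+CN^\kappa W .
\end{align}

Now let $u$ be as in the corollary. Fix a time interval $[t_0,t_0+T_0]$ with $T_0\le1$, and let $d(t)$ be the distance of $t$ to its endpoints. For $z$ with $t_0<t<t_0+T_0$, let $\lambda$ be the level of $u(z)$. Let $r$ be the largest dyadic number that satisfies \eqref{rz} and $\tau:=r^2\lambda^{1-m}\le d(t)/2$. Let $\mathcal B(z)$ be the cylinder that the $(\lambda,r)$-rescaling maps to $B_1$. The rescaled forcing has size $N=\cN\lambda^{q'-m}r^\beta\le1$.

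If the constraint \eqref{rz} determines $r$, then $\tau\gtrsim\lambda^{2\Theta}/H^2$, while $N^\kappa\le\lambda^{\kappa(q'-m)}\le\lambda^{2\Theta}$. Otherwise $\tau\approx d(t)$, while $N\le\cN\tau^{\beta/2}$. In both cases
\begin{align}\label{pot}
\frac{N^\kappa}\tau\le C(H)\,d(t)^{\beta\kappa/2-1}.
\end{align}

On $\mathcal B(z)$, both $u$ and $d(t)$ differ from their values at $z$ by at most a factor two. Hence intersecting cylinders have comparable dimensions, and the Whitney construction applies. Choose a maximal set of points $z_i$ whose cylinders, shrunk by a small fixed factor, are disjoint. Then the $\mathcal B(z_i)$ are locally finite and have bounded overlap, and the parts corresponding to $B_{1/8}$ cover the open time slab. So there is a partition of unity $\psi_i$ whose rescalings are admissible in \eqref{kato}.

In the original variables, the error term in \eqref{kato} is at most $CN^\kappa\tau^{-1}\int_{\mathcal B(z_i)}(|w|+\delta)$. When we sum over $i$, the derivatives of the $\psi_i$ cancel. We let $t'\downarrow t_0$ and use \eqref{pot}. For $E=\sup_{t_0\le t\le t_0+T_0}\int|w(t)|$ this gives
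\[
E\le\int|w(t_0)|+C(H)\,T_0^{\beta\kappa/2}(E+\delta).
\]
If $T_0=T_0(H)$ is small, then $E\le2\int|w(t_0)|+\delta$. Iterating over intervals of length $T_0$ proves the corollary.

\section{Proof of Lemma~\ref{L5}}

We write $\alpha$ for $\alpha'$. Define formal series $F_\mu$ by $F_\mu[\varphi]=F[\varphi+G_\mu F_\mu[\varphi]]$. Put
\[
\cP_\mu T=P_\mu T[P_\mu\,\cdot\,],\qquad\bar F_\mu=\cP_\mu F_\mu .
\]
Comparison with \eqref{V} shows that
\begin{align}\label{UF}
U_\mu[\phi]=G_\mu M_\mu\phi+G_\mu\bar F_\mu[G_\mu M_\mu\phi].
\end{align}
The operator $g_\mu=G_{2\mu}-G_\mu$ is $\mu^2$ times convolution with a rescaled Schwartz function, and $g_\mu=P_\mu g_\mu P_\mu$. By uniqueness of formal solutions,
\begin{align}\label{flow}
F_{2\mu}[\varphi]=F_\mu\big[\varphi+g_\mu F_{2\mu}[\varphi]\big].
\end{align}

Let $I_\mu=\cP_\mu(F_{2\mu}-F_\mu)$. Iterating \eqref{flow} expresses $I_\mu^{k,j}$ as a finite sum over trees with at least two vertices. The vertices carry operators $\bar F_\mu^{k',j'}$, and the edges carry $g_\mu$. The numbers $k'$ add up to $k$, and the positive integers $2k'+j'-1$ add up to $2k+j-1$. This allows an induction on $2k+j$.

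Since $\zeta$ is smooth and the kernel of $G_\ell$ has mass $O(\ell^2)$, we have $F_\ell\to F$ on smooth arguments as $\ell\to0$. Summing over dyadic $\ell$, we get
\begin{align}\label{tel}
\bar F_\mu=\cP_\mu F+\sum_{\ell<\mu}\cP_\mu I_\ell .
\end{align}

\medskip

For $Y\in\{L^\infty,X\}$ we write $T_\mu=O_Y(\mu^a)$ if
\[
\big\langle\||T_\mu|_\mu\|_Y^p\big\rangle^{1/p}\le C\mu^{a-\varsigma}
\]
for all $p<\infty$, all $\varsigma>0$ and all exponents $n'$ in \eqref{kn}, uniformly in $c\in J$ and dyadic $\mu\le1$. We denote by $\partial_\eta$ the derivative with respect to $\zeta$ in the direction $\eta$. For operators that depend on $\eta$, the supremum over the Cameron--Martin unit ball is taken inside the expectation. We need three rules.
\begin{itemize}
\item[a)] Insert an operator $T'$ into an operator $T$ through $g_\mu$. The quantity \eqref{kn} for the result is at most $C\mu^2|T|_\mu$ times the convolution of $|T'|_\mu$ with an integrable kernel at scale $\mu$, with a larger $n'$ on the right. So if one operator is $O_Y(\mu^a)$ and the other is $O_{L^\infty}(\mu^{a'})$, the result is $O_Y(\mu^{a+a'+2})$.
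\item[b)] For $\ell\le\mu$, $|\cP_\mu T|_\mu$ is bounded in the same way by a convolution of $|T|_\ell$ at scale $\mu$. So $\cP_\mu$ is bounded for both choices of $Y$, uniformly in $\ell$.
\item[c)] Suppose that $T_\mu=\cP_{\mu/2}T_\mu$, as is the case for $\bar F_\mu$. Then the kernel of $T_\mu$ is bounded by its own weighted averages at scale $\mu$. By H\"older's inequality, $O_X(\mu^a)$ therefore implies $O_{L^\infty}(\mu^{a-\theta})$. For the same reason, $O_{L^\infty}(\mu^a)$ follows from moment bounds on the weighted kernel at fixed points, because by periodicity the supremum costs only a factor $\mu^{-D/p}$.
\end{itemize}
We prove by induction that
\begin{align}\label{ind}
\bar F^{k,j}_\mu=O_{L^\infty}(\mu^{k\alpha-2}),\qquad\partial_\eta\bar F^{k,j}_\mu=O_X(\mu^{k\alpha-2+\theta}).
\end{align}
If this holds for all smaller values of $2k+j$, then a) and the Leibniz rule show that $I_\mu^{k,j}$ satisfies both bounds. For $k=0$, \eqref{ind} follows by scaling, because $\bar F_1^{0,j}$ is a deterministic multilinear Fourier multiplier with smooth, compactly supported symbol.

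\medskip

We begin with the second bound in \eqref{ind}. For $k=1$, the operator $\partial_\eta\bar F^{1,j}_\mu$ is a multilinear Fourier multiplier in $(\eta,\varphi_1,\dots,\varphi_j)$, and it is the rescaled version of the one for $\mu=1$. Its symbol is smooth. It is also compactly supported, since the frequencies of the $\varphi_i$ and of the output are bounded. So $\eta$ can be replaced by $P_{\mu/C}\eta$, and \eqref{noise} gives the claim.

For $k\ge2$ the term $F^{k,j}$ is deterministic, and $k\alpha-2+\theta>0$. We apply $\partial_\eta$ to \eqref{tel}, use b), and sum the geometric series.

\medskip

For the first bound we use the Gaussian Poincar\'e inequality \cite[Theorem 2.2]{Pisier},
\[
\big\langle|Z-\langle Z\rangle|^p\big\rangle\le C(p)\big\langle\sup_\eta|\partial_\eta Z|^p\big\rangle ,
\]
for the values $Z$ of the kernel of $\bar F_\mu^{k,j}$. With c) and the second bound, it gives
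\[
\bar F^{k,j}_\mu-\langle\bar F^{k,j}_\mu\rangle=O_{L^\infty}(\mu^{k\alpha-2}).
\]
The expectation vanishes for $k=1$, so let $k\ge2$.

Define the constants $E_\mu=\langle F_\mu^{k,j}[1,\dots,1]\rangle$. The kernel of $\langle I_\ell^{k,j}\rangle$ is translation invariant, with integral
\begin{align}\label{incr}
E_{2\ell}-E_\ell=O_{L^\infty}(\ell^{k\alpha-2}).
\end{align}
Its first spatial moments vanish by the reflection symmetry. In $\cP_\mu\langle I_\ell^{k,j}\rangle$ it acts on functions that are smooth at scale $\mu$. By Taylor's formula, it may be replaced there by its integral times the pointwise product $\mathsf m[\varphi_1,\dots,\varphi_j]=\varphi_1\cdots\varphi_j$. The error is of size $\ell^{k\alpha-2-\varsigma}(\ell/\mu)^2$, which is summable over $\ell<\mu$. Since $F^{k,j}$ is itself a multiple of $\mathsf m$, \eqref{tel} yields
\[
\langle\bar F_\mu^{k,j}\rangle=E_\mu\,\cP_\mu\mathsf m+O_{L^\infty}(\mu^{k\alpha-2}).
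\]

It remains to bound $E_\mu$. If $k\alpha>2$, then $F^{k,j}=0$, and we sum \eqref{incr} over $\ell<\mu$. If $k\alpha\le2$, we sum \eqref{incr} over $\mu\le\ell<1$, and we need $|E_1|\lesssim1$.

This is where the counterterms enter. On periodic functions set
\[
G_\infty=(\partial_t-A'(c)\Delta)^{-1}(1-\Pi),
\]
with values in functions of average zero, and define $F_\infty$ accordingly. For constant $\varphi$, the series $G_\infty F_\infty[\varphi]$ solves \eqref{ct} with $c+\varphi$ in place of $c$. The Laplacian term in $F$ has zero expectation, by stationarity. So the definition of the $h_k$ gives $\langle F_\infty^{k,j}[1,\dots,1]\rangle=0$.

By the choice of $k_0$, we have $G_\infty=G_1-\Pi$ on periodic functions. As in \eqref{flow}, it follows that
\[
\Pi F_\infty[\varphi]=\Pi\bar F_1\big[\varphi-\Pi F_\infty[\varphi]\big]\qquad\mbox{for constant }\varphi .
\]
Thus $\Pi F^{k,j}_\infty[1,\dots,1]$ differs from $\Pi\bar F_1^{k,j}[1,\dots,1]$ by a polynomial in the variables $\Pi\bar F_1^{k',j'}[1,\dots,1]$ with $2k'+j'<2k+j$. These have bounded moments by the induction hypothesis. Taking expectations gives $|E_1|\lesssim1$, and \eqref{ind} is proved.

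\medskip

By \eqref{UF}, we now have $U_\mu^{k,j}=O_{L^\infty}(\mu^{k\alpha})$ for all $k$ and $j$. By \eqref{rec} the same holds for $\partial_cU^{k,j}_\mu$, so the supremum over $c\in J$ can be taken inside the expectation. Since $\beta<\alpha$, for $k\ge1$ the sum
\[
\sum_\mu\mu^{-k\beta}\sup_{c\in J}\big\||U_\mu^{k,j}|_\mu\big\|
\]
has bounded moments of all orders. We take for $N$ the largest of the $k$-th roots of these sums, over $k\ge1$ and $k+j\le n+2$. This proves the lemma.

\begin{thebibliography}{99}

\bibitem{BDH} I.~Bailleul, A.~Debussche and M.~Hofmanov\'a. Quasilinear generalized parabolic Anderson model equation. \emph{Stoch. PDE Anal. Comp.} 7, 2019.

\bibitem{BHK} I.~Bailleul, M.~Hoshino and S.~Kusuoka. Regularity structures for quasilinear singular SPDEs. arXiv:2209.05025.

\bibitem{BGW} S.~Bruno, B.~Gess and H.~Weber. Optimal regularity in time and space for stochastic porous medium equations. arXiv:2110.01637.

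\bibitem{CV} L.~Caffarelli and J.~L. V\'azquez. Viscosity solutions for the porous medium equation. \emph{Proc. Sympos. Pure Math.} 65, 1999.

\bibitem{CFW} A.~Chandra, G.~de~Lima Feltes and H.~Weber. A priori bounds for 2-d generalised parabolic Anderson model. arXiv:2402.05544.

\bibitem{CF} A.~Chandra and L.~Ferdinand. A flow approach to the generalized KPZ equation. arXiv:2402.03101.

\bibitem{CS} H.~A. Chang-Lara and M.~S. Santos. H\"older regularity for non-variational porous media type equations. arXiv:2108.00464.

\bibitem{DGG} K.~Dareiotis, M.~Gerencs\'er and B.~Gess. Porous media equations with multiplicative space-time white noise. arXiv:2002.12924.

\bibitem{Duch} P.~Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

\bibitem{ES} S.~Esquivel and F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911.

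\bibitem{Evans} L.~C. Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111, 1989.

\bibitem{FG} M.~Furlan and M.~Gubinelli. Paracontrolled quasilinear SPDEs. \emph{Ann. Probab.} 47, 2019.

\bibitem{GH} M.~Gerencs\'er and M.~Hairer. A solution theory for quasilinear singular SPDEs. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem{Kup} A.~Kupiainen. Renormalization group and stochastic PDEs. \emph{Ann. Henri Poincar\'e} 17, 2016.

\bibitem{LSU} O.~A. Lady\v zenskaja, V.~A. Solonnikov and N.~N. Ural'ceva. \emph{Linear and quasilinear equations of parabolic type}. Amer. Math. Soc., 1968.

\bibitem{Lieberman} G.~M. Lieberman. \emph{Second order parabolic differential equations}. World Scientific, 1996.

\bibitem{LOTT} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. \emph{Invent. Math.} 237, 2024.

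\bibitem{OSSW} F.~Otto, J.~Sauer, S.~Smith and H.~Weber. A priori bounds for quasi-linear SPDEs in the full sub-critical regime. arXiv:2103.11039.

\bibitem{OW} F.~Otto and H.~Weber. Quasi-linear SPDEs in divergence form. \emph{Stoch. PDE Anal. Comp.} 7, 2019.

\bibitem{OWrough} F.~Otto and H.~Weber. Quasilinear SPDEs via rough paths. \emph{Arch. Ration. Mech. Anal.} 232, 2019.

\bibitem{Pisier} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. \emph{Lecture Notes in Math.} 1206, Springer, 1986.

\bibitem{SS} J.~Sauer and R.~Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

\bibitem{SZZ} H.~Shen, R.~Zhu and X.~Zhu. Global well-posedness for 2D generalized parabolic Anderson model via paracontrolled calculus. arXiv:2402.19137.

\bibitem{TW} M.~Tempelmayr and H.~Weber. A priori bounds for stochastic porous media equations via regularity structures. Preprint, 2025.

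\end{thebibliography}

\end{document}
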